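\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Uniqueness in convex planar domains]{Uniqueness and non-degeneracy of positive solutions for the nonlinear Schr\"odinger equation in convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem
\[
-\Delta u+\lambda u=u^p,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
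\]
in a smooth bounded convex domain $\Omega\subset\R^2$. We prove that for every $p>1$ and every $\lambda>0$ there is exactly one solution, and that it is non-degenerate with Morse index one. This extends Kwong's uniqueness theorem from discs to convex domains without any symmetry. The case $\lambda=0$, conjectured by Dancer, was settled recently by arguments which rely on scale invariance. The main new tool here is a maximum principle for the potential of the Pohozaev stress tensor.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the stationary nonlinear Schr\"odinger equation
\begin{equation}\label{P}\tag{$\mathscr P_\lambda$}
\begin{cases}
-\Delta u+\lambda u=u^p,\quad u>0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^2$ is a bounded domain, $p>1$ and $\lambda>0$. A least energy solution always exists, but the number of solutions depends on the domain. For large $\lambda$, least energy solutions concentrate at points of maximal distance from the boundary \cite{NW}, and non-contractible domains carry several solutions \cite{BC}. For the disc, the symmetry theorem of Gidas, Ni and Nirenberg and the ODE analysis of Kwong give a complete answer.

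\begin{Theorem}\cite{GNN,K}\label{thmA}
If $\Omega$ is a disc, then \eqref{P} has exactly one solution, and it is radial.
\end{Theorem}

For $\lambda=0$, Dancer \cite{D} conjectured that uniqueness holds in every convex domain. In the plane this was proved for domains with two axes of symmetry in \cite{D,DGP}, for least energy solutions and for $p$ close to $1$ in \cite{L}, and for large $p$ in \cite{DGIP,GILY}. The planar conjecture has now been settled by Chen, Luo, Peng, Zhong and Zhou \cite{CLPZZ} for smooth domains, and independently by Bartolucci, Cosentino, Dutta and Thizy \cite{BCDT} for arbitrary convex domains.

\begin{Theorem}\cite{BCDT,CLPZZ}\label{thmB}
Let $\Omega\subset\R^2$ be bounded and convex, $p>1$ and $\lambda=0$. Then \eqref{P} has exactly one solution. It is non-degenerate and has Morse index one.
\end{Theorem}

\begin{remark}\label{rem1}
Both proofs compare a solution $u$ with a least energy solution $v$ of a suitable second domain. At each point, exactly one translate and dilate of $v$ has the same value and gradient as $u$, and a Hopf-type argument is applied to the difference of the Hessians. Two obstacles appear when $\lambda>0$.
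\begin{itemize}
\item[(1)] Dilations no longer preserve the equation, so a single solution does not generate a comparison family.
\item[(2)] The nonlinearity changes sign. A priori, $u$ may consist of many weakly interacting peaks, with saddle points and local minima at small heights between them. At such points the value and gradient of $u$ are not matched by any solution having only one critical point.
\end{itemize}
\end{remark}

To our knowledge, uniqueness for $\lambda>0$ in general convex planar domains has remained open. Our main result proves it for smooth domains, in the whole range of parameters.

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be a smooth bounded convex domain, $p>1$ and $\lambda>0$. Then \eqref{P} has exactly one solution $u$. The operator $-\Delta+\lambda-pu^{p-1}$ with Dirichlet condition has trivial kernel and exactly one negative eigenvalue.
\end{theorem}

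We deduce Theorem \ref{main} from the solution of a Minkowski-type problem. Fix $0<\delta<\min\{1,p-1\}$. We call $(K,v)$ an \emph{admissible pair} if $K\subset\R^2$ is a bounded convex $C^{3,\delta}$ domain with boundary curvature $\kappa>0$ and $v$ solves \eqref{P} in $K$. Its \emph{flux} is
\[
\mu(\theta):=\frac{|\nabla v|^2}{2\kappa}\quad\text{at the point of $\partial K$ with outer normal }\nu(\theta):=(\cos\theta,\sin\theta).
\]
A function $\mu$ on the circle is \emph{centered} if $\int_0^{2\pi}\mu\,\nu\,d\theta=0$. Every flux is centered, by the Pohozaev identity.

\begin{theorem}\label{mink}
Let $p>1$ and $\lambda>0$. Every positive centered function $\mu\in C^{1,\delta}(\mathbb S^1)$ is the flux of an admissible pair, and this pair is unique up to translations.
\end{theorem}

\begin{remark}
The idea of comparing two solutions with the same flux is due to \cite{BCDT,CLPZZ}. It builds on Minkowski problems of the type studied by Jerison \cite{J} and on the comparison method of G\'alvez and Mira \cite{GM,M}. We also use the continuation in the flux from \cite{CLPZZ}, and the device by which both papers remove the assumption $\kappa>0$.

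Two ingredients are new, one for each obstacle in Remark \ref{rem1}. The first is an integral identity showing that the linearized Minkowski problem is non-degenerate along the continuation (Proposition \ref{kernel}). With it we construct a family of solutions whose values and gradients foliate the region
\[
P:=\tfrac12|\nabla u|^2+\tfrac1{p+1}u^{p+1}-\tfrac\lambda2u^2>0 .
\]
The second is a maximum principle (Proposition \ref{maxp}), which replaces the Hopf-type argument. Where $P>0$, the difference between the stress potentials of $u$ and of the matching solution is a quasiregular map. We extend one component of this map explicitly to $\{P\le0\}$ in such a way that no local maximum is created. Hence no comparison solution is needed in that region.
\end{remark}

Properties that were known for one particular solution now hold for all of them.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, the solution $u$ of \eqref{P} has least energy, is invariant under every isometry of $\Omega$, and is a $C^1$ function of $\lambda\in(0,\infty)$. Moreover, $u^{-(p-1)/2}$ is convex.
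\end{corollary}

We do not treat non-smooth domains or negative $\lambda$.

Section 2 collects basic identities and a monotonicity property of radial solutions. Section 3 treats the linearized Minkowski problem, and Section 4 constructs the comparison family. The maximum principle and the results above are proved in Section 5.

\textbf{Notations}. After a rescaling we take $\lambda=1$. We put $f(s)=|s|^{p-1}s-s$ and $F(s)=\int_0^sf$, and let $s_0>1$ be the positive zero of $F$. For $0\le s\le s_0$ we set
\[
G(s):=\sqrt{-2F(s)},\qquad A(s):=\int_0^sG .
\]
We write $\tau=(-\sin\theta,\cos\theta)$, and $Z_{\tau\tau}=\tau\cdot Z\tau$ for a matrix $Z$. A dot denotes $\partial_t$.

\section{Preliminaries}

Let $(K,v)$ be an admissible pair. Then $v\in C^{3,\delta}(\overline K)$, $v$ is analytic in $K$, and $\nabla v\ne0$ on $\partial K$ by Hopf's lemma. We write
\[
g=|\nabla v|,\quad \nu=-\nabla v/g,\quad H=D^2v,\quad P=\tfrac12g^2+F(v),\quad L=\Delta+f'(v).
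\]
On $\partial K$, $\nu$ is the outer normal. If $h$ is the support function of $K$, then $\partial K$ is parametrized by $h\nu+h'\tau$, and $\rho:=h''+h=1/\kappa$. Functions on $\partial K$ are regarded as functions of $\theta$. We shall use the following facts.

\begin{itemize}
\item[(P1)] The function $P$ is the classical $P$-function \cite{Sp}. The equation gives
\begin{equation}\label{gradP}
\nabla P=-(\cof H)\nabla v,\qquad H\nabla P=-(\det H)\nabla v .
\end{equation}
In particular, the derivative of $\nu$ in the direction $\nabla P$ vanishes. At a critical point of $v$ we have $D^2P=-(\det H)I$. On $\partial K$,
\begin{equation}\label{bdry}
H_{\tau\tau}=\partial_\nu g=-\kappa g,\qquad \partial_\nu P=-\kappa g^2<0 .
\end{equation}
Where $g\neq0$, let $\Theta$ be the angle of $\nu$. Then $\nabla P$ is $g^2\nabla\Theta$ rotated by a right angle, and $L(g\nu)=0$ gives $Lg=g|\nabla\Theta|^2$. Hence, if $L\phi=0$ and $\chi=\phi/g$,
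\begin{equation}\label{div}
\dv(g^{-2}\nabla P)=0,\qquad \dv(g^2\nabla\chi)+g^{-2}|\nabla P|^2\chi=0 .
\end{equation}

\item[(P2)] The local Pohozaev identity says that the rows of $T:=PI-\nabla v\otimes\nabla v$ are curl free. So there is a map $W:\overline K\to\R^2$, unique up to a constant, with
\[
DW=T .
\]
We call $W$ the \emph{stress potential}. It is the gradient of an Airy function; compare \cite{Sm}. Its boundary values $\Gamma(\theta)$ satisfy
\begin{equation}\label{Gamma}
\Gamma'=\mu\tau,\qquad \mu=P\rho .
\end{equation}
Thus $\mu$ is centered, and $\Gamma$ is a convex curve with outer normal $\nu$. Integrating $\dv W=2F(v)$ gives
\begin{equation}\label{poh}
2\int_KF(v)\,dx=\int_0^{2\pi}h\mu\,d\theta .
\end{equation}
For a radial solution one can take $W(x)=P(x)x$.

\item[(P3)] For $\phi\in C^2(\overline K)$ and $\chi=\phi/g$, define
\begin{equation}\label{J}
J[\phi]:=\det\begin{pmatrix}\phi&\nabla v^{T}\\ \nabla\phi&H\end{pmatrix}
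=\phi\det H+\nabla P\cdot\nabla\phi=g\,\nabla P\cdot\nabla\chi ,
\end{equation}
the last form being valid where $g\ne0$. On $\partial K$ define
\begin{equation}\label{Bdef}
\B\phi:=(P\chi')'-P\chi-\rho g\,\partial_\nu\phi=P(\chi''+\chi)+\rho^2J[\phi]/g .
\end{equation}
The two expressions agree by \eqref{bdry}. The second one gives, for $e\in\R^2$,
\begin{equation}\label{Bsym}
\B(\partial_ev)=0,\qquad \B(x\cdot\nabla v)=\mu,\qquad \B(x_1\partial_2v-x_2\partial_1v)=\mu' .
\end{equation}

\item[(P4)] An interior point where $\phi=0$ and $\nabla\phi=0$ is called a \emph{singular zero} of $\phi$. If $\phi\not\equiv0$ is analytic and $|\Delta\phi|\le C|\phi|$, its Taylor series at a singular zero begins with a harmonic polynomial of degree $n\ge2$. By unique continuation, a function with $|\Delta\phi|\le C|\phi|$ and zero Cauchy data on a boundary arc vanishes identically.
\end{itemize}

\begin{lemma}\label{alg}
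Let $Z$ be a symmetric trace-free $2\times2$ matrix with $Z_{\tau\tau}\ne0$. If $a\cdot\nu<0$ and $Za=\beta\nu$, then $\beta Z_{\tau\tau}>0$.
\end{lemma}

\begin{proof}
Since $Z^2=|\det Z|\,I\neq0$, we have $0>|\det Z|\,a\cdot\nu=\beta Z_{\nu\nu}=-\beta Z_{\tau\tau}$.
\end{proof}

Let $U_t$ be the radial solution of $\Delta U+f(U)=0$ in $\R^2$ with $U_t(0)=t$.

\begin{lemma}\cite{K}\label{kwong}
There is $t_0>s_0$ with the following properties. For $t>t_0$, $U_t$ has a zero. The solution $U_{t_0}$ is positive and decays exponentially together with its derivative. For $s_0<t<t_0$, $U_t$ is positive and oscillates about $1$.
\end{lemma}

Along $U_t$ we have $P'=-g^2/r$. For $t>s_0$ let $R=R(t)$ be the first radius at which $U_t=0$ or $P=0$. By Lemma \ref{kwong}, only the first alternative occurs for $t>t_0$, only the second for $t<t_0$, and $R(t_0)=\infty$. We read $(0,R]$ as $(0,\infty)$ when $t=t_0$.

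We have $U_t'<0$ on $(0,R]$, since at a first critical point $F(U_t)=P\ge0$ would force $U_t''<0$. Hence $R$ is $C^1$ for $t\ne t_0$. Also $R\to\infty$ as $t\to t_0$, and $R\to0$ as $t\to s_0$.

The next proof uses Kwong's test function $rU'+\beta U$.

\begin{lemma}\label{rad}
Let $t>s_0$, $\phi=\dot U_t$, $\chi=\phi/g$ and $q_t:=P\chi-rg^2\chi'$. Then
\[
\chi'<0,\qquad q_t>0,\qquad q_t'=P\chi'\qquad\text{on }(0,R].
\]
Moreover, $J[\phi]>0$ for $0\le r\le R$.
\end{lemma}

\begin{proof}
Write $U=U_t$. By \eqref{div}, $(rg^2\chi')'=-g^2\chi/r$, and so $q_t'=P\chi'$. Since $rg^2\chi'\to0$ as $r\to0$, we have $\chi'<0$ and $q_t>0$ up to and including the first zero $r_*$ of $\phi$. We may therefore assume that $r_*<R$.

We claim that $U(r_*)>1$. Otherwise $U(r_1)=1$ for some $r_1\le r_*$. Then $L(U-1)>0$ on $[0,r_1)$ by the convexity of $f$, whereas $\int_0^{r_1}\phi L(U-1)\,r\,dr=r_1\phi(r_1)U'(r_1)\le0$.

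Put $\beta=\frac2{p-1}(1-U(r_*)^{1-p})>0$, $z=rU'+\beta U$ and $\chi_0=z/g$. Then $Lz=2U(1-(U/U(r_*))^{p-1})$. So, up to and including a possible second zero of $\phi$,
\begin{equation}\label{wr}
rg^2(\chi\chi_0'-\chi_0\chi')=\int_0^r\phi\,Lz\;r\,dr<0 .
\end{equation}
At $r_*$ this gives $\chi_0(r_*)<0$. Using $g'=f(U)-g/r$, we find
\[
\Big(\frac{\chi_0}r\Big)'=-\frac{\beta\,(g^2+Uf(U))}{rg^2}=-\frac{\beta}{rg^2}\Big(2P+\frac{p-1}{p+1}U^{p+1}\Big)<0 .
\]
Thus, beyond $r_*$, $\chi_0/r$ is negative and decreasing, while $\chi/\chi_0$ is positive and increasing by \eqref{wr}. Their product $\chi/r$ is negative with negative derivative. Hence $\phi$ has no second zero, and $\chi'<\chi/r<0$ on $(r_*,R]$.

It follows that $q_t>(P-g^2)\chi=(F(U)-g^2/2)\chi$ on $(r_*,R]$. This is positive at $r=R$, and for all large $r$ if $t=t_0$. As $q_t$ decreases, it is positive throughout. Finally, $J[\phi]=-g^3\chi'/r$ for $r>0$, and $J[\phi](0)=f(t)^2/4$.
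\end{proof}

Define
\begin{equation}\label{omega}
\omega(t):=\begin{cases}R\,P(R),&t>t_0,\\ 0,&t=t_0,\\ -A(U_t(R)),&s_0<t<t_0.\end{cases}
\end{equation}
For $t>t_0$ this is the flux of the admissible pair $(B_{R(t)},U_t)$.

\begin{lemma}\label{om}
The function $\omega$ is locally Lipschitz, $\dot\omega(t)=q_t(R(t))>0$ for $t\ne t_0$, and $\omega(t)$ and $P(R(t))$ tend to $\infty$ as $t\to\infty$.
\end{lemma}

\begin{proof}
At fixed $r$ we have $\dot P=g^2(\chi/r-\chi')$, that is,
\begin{equation}\label{qrad}
q_t=(P-g^2)\chi+r\dot P .
\end{equation}
For $t>t_0$ we have $\dot R=\chi(R)$ and $(rP)'=P-g^2$, so $\dot\omega=q_t(R)$. For $t<t_0$ we have $\dot R=\chi-R\chi'$ and $G(U_t)=g$ at $r=R$, so $\dot\omega=-Rg^2\chi'=q_t(R)$.

Fix $r_1$ with $U_{t_0}(r_1)<s_0$. Since $(rP)'<0$ where $0<U_t<s_0$, for $t$ near $t_0$ we have $-A(U_t(r_1))\le\omega(t)\le r_1P(r_1)$. As $r_1$ can be taken large, $\omega$ is continuous at $t_0$. It is Lipschitz there because $0<\dot\omega(t)<q_t(r_1)$.

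As $t\to\infty$, $t^{-1}U_t(t^{-(p-1)/2}r)$ converges in $C^1_{loc}$ to a radial solution of $\Delta V+|V|^{p-1}V=0$, which has a simple first zero. So $P(R)$ is of order $t^{p+1}$ and $\omega$ is of order $t^{(p+3)/2}$.
\end{proof}

\section{Non-degeneracy of the linearized Minkowski problem}

For an admissible pair, let $\mathcal H$ be the space of functions in $H^1(K)$ with trace in $H^1(\partial K)$. On $\mathcal H$ consider the symmetric form
\[
Q(\phi,\psi)=\int_K\big(\nabla\phi\cdot\nabla\psi-f'(v)\phi\psi\big)dx+\int_0^{2\pi}P\Big[\Big(\frac\phi g\Big)'\Big(\frac\psi g\Big)'+\frac{\phi\psi}{g^2}\Big]d\theta .
\]
For $\phi\in C^2(\overline K)$, integration by parts gives
\begin{equation}\label{green}
Q(\phi,\psi)=-\int_K\psi\,L\phi\,dx-\int_0^{2\pi}\frac\psi g\,\B\phi\,d\theta .
\end{equation}
Let $\N$ be the kernel of $Q$. Its elements solve $L\phi=0$ and $\B\phi=0$ weakly. Using these two equations alternately gives $\chi\in H^{3/2}(\mathbb S^1)$, $\phi\in H^2(K)$, $\chi\in H^{5/2}(\mathbb S^1)$, $\phi\in C^{1,\delta}(\overline K)$, and finally $\phi\in C^{2,\delta}(\overline K)$. By \eqref{Bsym}, $\partial_1v,\partial_2v\in\N$.

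We have $Q(v,v)=-(p-1)\int_Kv^{p+1}<0$. We say that the pair has \emph{index one} if $Q$ is not negative definite on any two-dimensional subspace. In that case $Q\ge0$ on the $Q$-orthogonal complement of $v$, and therefore
\begin{equation}\label{null}
Q(\psi,v)=Q(\psi,\psi)=0\quad\Longrightarrow\quad\psi\in\N .
\end{equation}

\begin{lemma}\label{disc}
For $t>t_0$, the pair $(B_{R(t)},U_t)$ has index one.
\end{lemma}

\begin{proof}
Radial functions are $Q$-orthogonal to functions with zero mean on all circles centered at $0$. If $\psi=gw$ is of the second kind, smooth, and zero near the origin, then $Lg=g/r^2$ and Wirtinger's inequality give
\[
Q(\psi,\psi)=\int_{B_R}g^2\Big(w_r^2+\frac{w_\theta^2-w^2}{r^2}\Big)dx+\int_0^{2\pi}P\,(w_\theta^2-w^2)\,d\theta\ge0 .
\]
By density, $Q\ge0$ on all functions of the second kind.

Let $\phi=\dot U_t$. It has a zero $r_*<R$, since otherwise $Q\ge0$ on $H^1_0$. By Lemma \ref{rad} this zero is unique, $\chi(R)<0$, and $\B\phi=q_t(R)>0$. For radial $\psi=\phi w$ vanishing near $r_*$, \eqref{green} gives
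\[
Q(\psi,\psi)=\int_{B_R}\phi^2|\nabla w|^2dx-2\pi q_t(R)\chi(R)w(R)^2\ge0 .
\]
So $Q\geq0$ on a subspace of codimension one.
\end{proof}

The nodal argument in the next lemma is classical; see \cite{CC,Ch,L}.

\begin{lemma}\label{struct}
Let $(K,v)$ have index one. Then:
\begin{itemize}
\item[(1)] $L$ has trivial kernel in $H^1_0(K)$;
\item[(2)] no $\phi\in\N\setminus\{0\}$ has a singular zero;
\item[(3)] $v$ has exactly one critical point $x_v$, which is non-degenerate and is also the only critical point of $P$, and $0<P\le P(x_v)$ in $\overline K$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) If $\phi\in H^1_0(K)$ and $L\phi=0$, then $\phi\in\N$ by \eqref{null}. So $\partial_\nu\phi=0$, and $\phi\equiv0$ by (P4).

(2) Suppose that $\{\phi\ne0\}\subset\overline K$ has three components $D_1,D_2,D_3$. The form $Q$ vanishes on the span of $\phi1_{D_1}$ and $\phi1_{D_2}$, and this span contains some $\psi\ne0$ with $Q(\psi,v)=0$. By \eqref{null}, $\psi$ is analytic in $K$. This is impossible because $\psi=0$ on $D_3$. So there are at most two components. At a singular zero there would be four sectors of alternating sign, and a Jordan curve in $\{\phi>0\}$ closed up through this point would separate two negative sectors. This would produce a third component.

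(3) Apply (2) to the functions $\partial_ev$. It follows that $\det H\ne0$ at critical points of $v$, and that $\nabla P\ne0$ at all other points by \eqref{gradP}. Each zero of $\nabla P$ has index $+1$, since $D^2P=-(\det H)I$ there. By \eqref{bdry} and the Poincar\'e--Hopf theorem, there is exactly one zero. Again by \eqref{bdry}, it is the maximum point of $P$. The minimum of $P$ is therefore attained on $\partial K$, where $P>0$.
\end{proof}

To identify $\N$ we need an inequality for one-dimensional solutions. For $b>0$ let $M(b)>s_0$ solve $F(M)=b$, and put
\[
\gamma(s,b)=\sqrt{2(b-F(s))},\qquad
\sigma(b)=\int_0^{M(b)}\frac{s^{p+1}}\gamma\,ds\Big/\int_0^{M(b)}\frac{s^2}\gamma\,ds .
\]

\begin{lemma}\label{oneD}
Fix $b_0>0$, and let $\sigma_0=\sigma(b_0)$,
\[
k(s)=s^{p+1}-\sigma_0s^2,\qquad S(s,b)=\int_0^s\frac{k(s')}{\gamma(s',b)}\,ds',\qquad \Lambda=S+\gamma^4S_{bb}.
\]
Then $(p+3)\sigma_0>2(p+1)$. For $0<b\le b_0$ and $0<s<M(b)$ we have $\Lambda(s,b)\le0$, with strict inequality if $s\le1$.
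\end{lemma}

\begin{proof}
Integration by parts gives $\int_0^M\gamma=\int_0^Msf/\gamma$. Hence
\[
0<\int_0^M\frac b\gamma\,ds=\int_0^M\frac{F+sf/2}\gamma\,ds=\int_0^M\Big(\frac{p+3}{2(p+1)}s^{p+1}-s^2\Big)\frac{ds}\gamma .
\]
This is the first claim. In particular $\sigma_0>1$.

Next we show that $\sigma$ is increasing. With $s=Mx$,
\[
\gamma^2=M^2(1-x^2)(c\,a(x)-1),\qquad c=\frac{2M^{p-1}}{p+1}>1,\qquad a(x)=\frac{1-x^{p+1}}{1-x^2}\geq1,
\]
and $a$ is increasing. So $\sigma/M^{p-1}$ is the mean of $x^{p-1}$ on $(0,1)$ for the weight $x^2[(1-x^2)(ca-1)]^{-1/2}$. For $c_2>c_1$, the ratio of the second weight to the first is $[(c_1a-1)/(c_2a-1)]^{1/2}$, which increases with $x$. By Chebyshev's inequality the mean increases with $c$, and hence so does $\sigma$. Consequently the smooth function $I(b):=S(M(b),b)$ satisfies
\begin{equation}\label{I}
I(b)\le0\quad\text{for }0<b\le b_0,\qquad I(b_0)=0 .
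\end{equation}

We have $S_{bb}=3\int_0^sk\gamma^{-5}$. Let $s_1>1$ be the positive zero of $k$. For $s\le s_1$ it is clear that $\Lambda<0$. For $s>s_1$, the function $k/f=s(s^{p-1}-\sigma_0)/(s^{p-1}-1)$ is positive and increasing, so
\[
S_{bb}\le\frac{k(s)}{f(s)}\int_{s_1}^s3f\gamma^{-5}\le\frac{k}{f\gamma^3}.
\]
Therefore $\Lambda_s=4k/\gamma-4\gamma^2fS_{bb}\ge0$ for $s>s_1$. As $s\to M(b)$ we have $\gamma^4S_{bb}\to0$, so $\Lambda\to I(b)\le0$. This proves the lemma.
\end{proof}

\begin{proposition}\label{kernel}
If $(K,v)$ has index one, then $\N=\operatorname{span}\{\partial_1v,\partial_2v\}$.
\end{proposition}

\begin{proof}
Suppose that $\phi\in\N$ is independent of $\partial_1v,\partial_2v$. By Lemma \ref{struct}(2), $J=J[\phi]$ has no zero in $K$, and we may assume $J>0$. Then \eqref{Bdef} gives $\chi''+\chi\le0$ on $\partial K$. Normalize $W$ so that the curve $\Gamma$ encloses the origin. Its support function $\Gamma\cdot\nu$ is then positive, and $(\Gamma\cdot\nu)''+\Gamma\cdot\nu=\mu$. Thus
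\[
X:=\int_0^{2\pi}\mu\chi\,d\theta=\int_0^{2\pi}(\Gamma\cdot\nu)(\chi''+\chi)\,d\theta\le0 .
\]
We have $Lv=(p-1)v^p$, $\B v=2\mu$ and $L(x\cdot\nabla v)=-2f(v)$. By \eqref{Bsym} and \eqref{green}, the relations $Q(v,\phi)=Q(x\cdot\nabla v,\phi)=0$ read
\[
(p-1)\int_Kv^p\phi\,dx=-2X,\qquad 2\int_K(v^p-v)\phi\,dx=X .
\]
Apply Lemma \ref{oneD} with $b_0=P(x_v)$. These two relations give
\begin{equation}\label{neg}
\int_Kk'(v)\phi\,dx=\frac{(p+3)\sigma_0-2(p+1)}{p-1}\,X\le0 .
\end{equation}

We now show that this integral is positive. Evaluate $S$, its derivatives and $\Lambda$ at $(s,b)=(v,P)$, so that $\gamma=g$. This is allowed by Lemma \ref{struct}(3). On $\overline K\setminus\{x_v\}$ define
\[
\mathcal V=g^2S_b\nabla\chi+\frac{k(v)\chi}g\nabla v+\frac{S\chi}{g^2}\nabla P .
\]
We have $S_s=k/g$, $S_{bs}=-k/g^3$ and $\dv(k\nabla v/g)=k'g-kg^{-3}\nabla v\cdot\nabla P$. Together with \eqref{div} and \eqref{J}, this yields
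\begin{equation}\label{ident}
\dv\mathcal V=k'(v)\phi+g^{-3}\Lambda J .
\end{equation}
The field $\mathcal V$ vanishes on $\partial K$. Near $x_v$, $g$ is comparable to $|x-x_v|$ and $b_0-P=O(g^2)$. Taking $\gamma$ as the variable of integration,
\[
S(s,b)=I(b)-\int_0^{\gamma(s,b)}\frac kf\big(M(b-\tfrac12w^2)\big)\,dw .
\]
By \eqref{I}, it follows that $S=-kg/f+O(g^2)$ and $S_b=-k/(fg)+O(1)$. Hence
\[
\mathcal V=\frac{k\phi}{fg^2}\big(g\nabla g+f\nabla v-\nabla P\big)+O(1)=O(1).
\]
Integrate \eqref{ident} outside a small disc about $x_v$ and let the radius tend to zero. We obtain
\[
\int_Kk'(v)\phi\,dx=-\int_Kg^{-3}\Lambda J\,dx>0,
\]
which contradicts \eqref{neg}.
\end{proof}

\section{Construction of the comparison family}

Let $X^j$ be the space of centered functions in $C^{j,\delta}(\mathbb S^1)$. A translation makes the support function of any domain centered.

\begin{lemma}\label{local}
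Let $(K,v)$ have index one, support function $h\in X^3$ and flux $\mu$. Each $\tilde h\in X^3$ near $h$ defines a domain with a unique solution near $v$, which is $C^1$ in $\tilde h$, and the resulting pair has index one. The map sending $\tilde h$ to the flux is a $C^1$ diffeomorphism onto a neighbourhood of $\mu$ in $X^1$. If $\phi$ is the variation of $v$, then the variations of $\mu(\theta)$ and of the boundary value $P(\theta)$ are
\begin{equation}\label{var}
\B\phi\qquad\text{and}\qquad \rho J[\phi]/g .
\end{equation}
\end{lemma}

\begin{proof}
Extend the boundary map $h\nu+h'\tau\mapsto\tilde h\nu+\tilde h'\tau$ to a $C^{2,\delta}$ diffeomorphism depending affinely on $\tilde h$, and pull the equation back to $K$. By Lemma \ref{struct}(1), the implicit function theorem gives a locally unique solution in $C^{2,\delta}(\overline K)$. It is positive because $g>0$ on $\partial K$.

By Proposition \ref{kernel}, the eigenvalues of $Q$ relative to $L^2(K)$ satisfy $\alpha_1<0=\alpha_2=\alpha_3<\alpha_4$. They vary continuously, and zero is always at least a double eigenvalue. So the index remains one.

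If $\chi$ is the variation of $h$, then $\phi\in C^{2,\delta}(\overline K)$ solves $L\phi=0$ with $\phi=g\chi$ on $\partial K$. The variation of $P(\theta)$ is $\nabla v\cdot\nabla\phi+\nabla P\cdot(\chi\nu+\chi'\tau)=\rho J[\phi]/g$. By \eqref{Bdef}, that of $\mu=P\rho$ is $\B\phi$. As a map from $C^{3,\delta}$ to $C^{1,\delta}$, $\chi\mapsto\B\phi$ is a compact perturbation of the isomorphism $\chi\mapsto(P\chi')'-P\chi$. Its kernel is spanned by $\cos\theta$ and $\sin\theta$, by Proposition \ref{kernel}. Its range therefore has codimension two, and it lies in $X^1$. So it is an isomorphism from $X^3$ to $X^1$, and the inverse function theorem applies.
\end{proof}

Fix a positive $\mu\in X^1$. By Lemma \ref{om} we can choose $t_*>t_0$ with $\omega(t_*)<\min\mu$, and then $\vartheta\in C^1_c((t_0,\infty))$ with $\vartheta\ge0$, $\vartheta(t_*)=1$ and $\dot\vartheta\ge-\dot\omega/(2\max\mu)$. For $t>t_0$ put
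\[
\mu_t:=\omega(t)+\vartheta(t)\big(\mu-\omega(t_*)\big)\in X^1 .
\]
Then $\mu_t>0$, $\dot\mu_t>0$ and $\mu_{t_*}=\mu$. Choose $t_0<t_1<t_2$ with $\operatorname{supp}\vartheta\subset(t_1,t_2)$.

\begin{proposition}\label{family}
There is a $C^1$ family $(K_t,v_t)$, $t>t_0$, of pairs of index one with flux $\mu_t$, equal to $(B_{R(t)},U_t)$ for $t\notin(t_1,t_2)$, such that $J[\dot v_t]>0$ on $\overline{K_t}$.
\end{proposition}

\begin{proof}
By Lemmas \ref{disc} and \ref{local}, the radial family for $t\le t_1$ has a maximal continuation to an interval $(t_0,\bar t)$, with centered support functions $h_t$. Write $\phi=\dot v_t$, so that $L\phi=0$ and $\B\phi=\dot\mu_t>0$.

\emph{Step 1: $J[\phi]>0$.} This holds for $t\le t_1$ by Lemma \ref{rad}. Suppose that it first fails at some $t$, so that $J\ge0$ on $\overline{K_t}$ and $J(y_0)=0$. No derivative $\partial_ev_t$ with $e\neq0$ vanishes at $y_0$ together with its gradient, by Lemma \ref{struct}(2) and \eqref{bdry}. So after adding some $\partial_av_t$ to $\phi$, which changes neither $J[\phi]$ nor $\B\phi$, we have $\phi(y_0)=0$ and $\nabla\phi(y_0)=0$.

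Suppose that $y_0\in\partial K_t$. Then $Z=D^2\phi(y_0)$ is trace free, and $\B\phi>0$ gives $Z_{\tau\tau}>0$. Since $y_0$ is a minimum point of $J$, we have $Z\nabla P=\nabla J(y_0)=\beta\nu$ with $\beta\le0$. This contradicts Lemma \ref{alg} and \eqref{bdry}.

Suppose that $y_0\in K_t$, and let $\phi_n$ be the leading harmonic polynomial of $\phi$, of degree $n\ge2$. If $\nabla v_t(y_0)=0$, then the leading term of $J$ is $(1-n)\det H(y_0)\,\phi_n$. This changes sign, a contradiction. Otherwise choose $e$ with $\partial_ev_t(y_0)\ne0$. The gradient of $\phi/\partial_ev_t$ has an isolated zero of index $1-n\ne0$ at $y_0$. So the corresponding quotient for a slightly smaller $t$ also has a critical point. At that point $J=0$, contrary to the choice of $t$.

\emph{Step 2: $\bar t=\infty$.} Suppose not, and let $t_1\le t<\bar t$. By Step 1 and \eqref{var}, the boundary value $P(\theta)$ increases with $t$. So $\rho=\mu_t/P\le C$, and all $K_t$ lie in a fixed disc. Then \eqref{poh} and H\"older's inequality give $\int v_t^{p+1}\le C$, and the equation bounds $v_t$ in $H^1_0$. Hence $v_t^p$ is bounded in $L^2$. Comparison with the solution of $-\Delta w=v_t^p1_{K_t}$ in the fixed disc gives $v_t\le C$. A quadratic barrier at each supporting line then gives $g\le C$ on $\partial K_t$. Therefore $\rho\ge1/C$.

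The domains are thus uniformly $C^{1,1}$, and $v_t$ is bounded in $C^{1,\delta}$. Using $\rho=\mu_t/P$ and the Schauder estimates twice, we bound $h_t$ and $v_t$ in $C^{3,\delta}$. Along a sequence $t\to\bar t$, $P(\theta)$ converges in $C^{1,\delta}$, so $h_t$ converges in $X^3$. The limit is an admissible pair with flux $\mu_{\bar t}$. It has index one, since a two-dimensional negative subspace would persist under perturbation. Lemma \ref{local} at this pair continues the family beyond $\bar t$, a contradiction.

\emph{Step 3.} For $t\ge t_2$ the flux is constant, so $x_1\partial_2v_t-x_2\partial_1v_t\in\N$ by \eqref{Bsym}. Its boundary value is $gh_t'$. By Proposition \ref{kernel}, $h_t'$ is a combination of $\cos\theta$ and $\sin\theta$, so $K_t$ is a disc centered at $0$. By Theorem \ref{thmA} and the strict monotonicity of $\omega$, $v_t=U_t$.
\end{proof}

We complete the family by setting $K_t=B_{R(t)}$ and $v_t=U_t$ for $s_0<t\le t_0$, with $K_{t_0}=\R^2$. For $t<t_0$ these solutions stop at $P=0$ rather than at height zero. Let
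\begin{align*}
\mathcal D&=\{(y,t):t>s_0,\ y\in\overline{K_t}\},\\
\mathcal O&=\{(s,\xi)\in[0,\infty)\times\R^2:\tfrac12|\xi|^2+F(s)\ge0\}\setminus\{(0,0),(s_0,0)\}.
\end{align*}
Both sets are connected three-dimensional $C^1$ manifolds with boundary.

\begin{proposition}\label{fol}
The map $\Phi(y,t)=(v_t(y),\nabla v_t(y))$ is a $C^1$ diffeomorphism of $\mathcal D$ onto $\mathcal O$. If $\Phi(y,t)\to(s_0,0)$, then $(y,t)\to(0,s_0)$.
\end{proposition}

\begin{proof}
By Lemma \ref{struct}(3) and the definition of $R$, $\Phi$ maps interior to interior and boundary to boundary. Its Jacobian is $J[\dot v_t]>0$, so it is a local diffeomorphism.

A sequence leaving all compact subsets of $\mathcal D$ has a subsequence of one of three types.
\begin{itemize}
\item If $t\to s_0$, then $y\to0$ and $\Phi\to(s_0,0)$.
\item If $t\to t_0$ and $|y|\to\infty$, then $\Phi\to(0,0)$, because $U_t$ and $P$ are non-negative and decrease in $r$.
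\item If $t\to\infty$, then $|\Phi|\to\infty$ by Lemma \ref{om}.
\end{itemize}
This proves the last assertion and shows that $\Phi$ is proper. So $\Phi$ is a covering map. Each $v_t$ has only one critical point, its maximum. Hence for large $s$ the only preimage of $(s,0)$ is $(0,s)$, and the covering has one sheet.
\end{proof}

\section{Uniqueness and non-degeneracy of the positive solutions}

Let $(\Omega,u)$ be any admissible pair, with no assumption on its index. Let $\mu$ be its flux and $W$ its stress potential, with boundary values $\Gamma$. Let $v_t$ be the family of Section 4 for this $\mu$. On the set
\[
\Omega_+:=\{x\in\overline\Omega:\tfrac12|\nabla u|^2+F(u)>0\}\supset\partial\Omega,
\]
Proposition \ref{fol} defines $C^1$ functions $y(x)$ and $t(x)$ by
\begin{equation}\label{match}
u(x)=v_t(y),\qquad\nabla u(x)=\nabla v_t(y).
\end{equation}
The quantities $g,\nu,P,T$ have the same values for $u$ at $x$ and for $v_t$ at $y$, so we use the same letters for both. We write $P_t$ for the $P$-function of $v_t$ when it is differentiated in $y$. Put $\phi=\dot v_t(y)$, $H=D^2v_t(y)$ and
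\[
E(x):=D^2u(x)-H .
\]
The matrix $E$ is symmetric, and it is trace free by the equation. Differentiating \eqref{match} gives
\begin{equation}\label{dmatch}
\begin{pmatrix}\phi&\nabla v_t^{T}\\ \nabla\phi&H\end{pmatrix}\begin{pmatrix}dt\\ dy-dx\end{pmatrix}=\begin{pmatrix}0\\ E\,dx\end{pmatrix},
\qquad\text{and so}\qquad \nabla t=\frac{E\nabla P_t}{J[\phi]} .
\end{equation}
Our aim is to show that $t\equiv t_*$ on $\partial\Omega$.

Fix a unit vector $e=\nu(\theta_0)$, to be chosen later, and normalize $W$ by $\Gamma(\theta_0)=0$. We normalize the stress potential $W_t$ of $v_t$, with boundary values $\Gamma_t$, by
\begin{equation}\label{norm}
\begin{aligned}
W_t(y)&=P_t(y)\,y-\omega(t)e&&\text{for }s_0<t\le t_1,\\
\Gamma_t(\theta_0)&=\Gamma(\theta_0)&&\text{for }t_0<t\le t_*,\\
\Gamma_t(\theta_0+\pi)&=\Gamma(\theta_0+\pi)&&\text{for }t\ge t_* .
\end{aligned}
\end{equation}
These conditions agree where they overlap, by \eqref{omega} and $\mu_{t_*}=\mu$. The map $W_t(y)$ is locally Lipschitz on $\mathcal D$ and is $C^1$ for $t\ne t_0,t_*$.

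\begin{lemma}\label{mpos}
The function $m:=(P-g^2)\phi-\nabla v_t\cdot\dot W_t$, defined for $t\ne t_0,t_*$, has a positive lower bound on each compact subset of the interior of $\mathcal D$.
\end{lemma}

\begin{proof}
Let $t\le t_1$ and $r=|y|<r'<R(t)$. By \eqref{qrad} and Lemmas \ref{rad} and \ref{om},
\[
m=g\big(q_t(r)-\dot\omega(t)\,\nu\cdot e\big)\ge g\big(q_t(r)-q_t(r')\big).
\]
The right-hand side is positive and continuous, also across $t=t_0$ and at $r=0$, where it equals $F(t)$.

Let $t>t_0$, and put $q=m/g=(P-g^2)\chi+\nu\cdot\dot W_t$. From $D\dot W_t=\dot T$ we obtain, for differentials in $y$,
\[
\nu\cdot d\dot W_t=g\,d\phi-f(v_t)\chi\,dv_t,\qquad\text{and so}\qquad dq=P\,d\chi+\dot W_t\cdot d\nu .
\]
By (P1) and \eqref{J}, $\nabla P_t\cdot\nabla q=PJ[\phi]/g>0$. Thus $q$ has no critical point. It tends to $+\infty$ at the maximum point of $v_t$, where $m=P\phi$ and $\phi=J[\phi]/\det H>0$.

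On $\partial K_t$ we have $\dot\Gamma_t=\dot W_t+T(\chi\nu+\chi'\tau)$, so $q=\nu\cdot\dot\Gamma_t$. Since $\dot\Gamma_t'=\dot\mu_t\tau$ with $\dot\mu_t>0$, this is the support function of a convex curve. That curve passes through the origin by \eqref{norm}. Hence $q\ge0$ on $\partial K_t$, and $m>0$ in $K_t$. The same argument applies to both one-sided derivatives at $t_*$, and the lemma follows by continuity.
\end{proof}

Define $\eta(x):=W(x)-W_{t(x)}(y(x))$ on $\Omega_+$, and
\[
\zeta:=\begin{cases}e\cdot\eta&\text{where }P>0,\\ \zeta_0:=e\cdot W-A(u)&\text{where }P\le0 .\end{cases}
\]
Note that $P\le0$ implies $0<u\le s_0$. At points of $\Omega_+$ close to $\{P=0\}$ we have $t<t_0$, and
\begin{equation}\label{near}
\zeta=e\cdot W-P\,e\cdot y-A\big(U_t(R(t))\big).
\end{equation}
By Proposition \ref{fol}, $\zeta$ is therefore continuous on $\overline\Omega$.

\begin{proposition}\label{maxp}
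We have $\max_{\overline\Omega}\zeta=\max_{\partial\Omega}\zeta$.
\end{proposition}

\begin{proof}
Otherwise the set of maximum points of $\zeta$ is a compact subset of $\Omega$. Let $x_0$ be a boundary point of this set. Then $x_0$ is a maximum point near which $\zeta$ is not constant. We exclude five cases.

\emph{Case 1: $P(x_0)>0$.} Near $x_0$ the map $\eta$ is Lipschitz, and almost everywhere
\begin{equation}\label{deta}
d\eta=-\dot W_t\,dt-T(dy-dx).
\end{equation}
On the level sets $\{t=t_0\}$ and $\{t=t_*\}$ we have $dt=0$ almost everywhere, and there we let $\dot W_t$ stand for any of its limit values. By \eqref{dmatch} and \eqref{deta}, $D\eta=\mathcal ME$ with a bounded matrix $\mathcal M$. Since $\det T=P(P-g^2)$ and $(\cof T)\nabla v_t=P\nabla v_t$,
\[
\det\mathcal M=\frac1{J[\phi]}\det\begin{pmatrix}\phi&\nabla v_t^{T}\\ \dot W_t&T\end{pmatrix}=\frac{Pm}{J[\phi]}\ge c>0
\]
near $x_0$, by Lemma \ref{mpos}. As $\det E=-|E|^2/2$, we get $|D\eta|^2\le-C\det D\eta$. So $\eta$ is quasiregular up to a reflection, and hence it is constant or open near $x_0$ \cite[Section 5.5]{AIM}. Both alternatives contradict the choice of $x_0$.

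\emph{Case 2: $P(x_0)<0$.} We have
\begin{equation}\label{dz0}
\nabla\zeta_0=Pe-\big(\partial_eu+G(u)\big)\nabla u .
\end{equation}
If this vanishes at $x_0$, then $\nabla u=(\partial_eu)e$ there. Taking the product with $e$ and using $2P=g^2-G^2$, we get $(\partial_eu+G)^2=0$. Then $P=0$, a contradiction.

\emph{Case 3: $P(x_0)=0$, $\nabla u(x_0)\ne0$ and $\nu(x_0)\ne e$.} Here $0<u(x_0)<s_0$, so $\zeta_0$ is smooth near $x_0$. Along a radial solution, $(A(U_t)-rP)'=\frac12(g-G(U_t))^2$. At nearby points of $\Omega_+$ we have $y=r\nu$ with $r$ bounded away from $0$, $R(t)-r=O(P)$ and $g-G=O(P)$. So \eqref{near} gives
\[
\zeta-\zeta_0=Pr(1-\nu\cdot e)-\frac12\int_r^{R(t)}\big(g-G(U_t)\big)^2=Pr(1-\nu\cdot e)+O(P^3)\ge0 .
\]
Thus $\zeta\ge\zeta_0$ near $x_0$, and $x_0$ is also a local maximum of $\zeta_0$. But \eqref{dz0} gives $\nabla\zeta_0(x_0)=g^2(1-\nu\cdot e)\nu\ne0$.

\emph{Case 4: $P(x_0)=0$, $\nabla u(x_0)\ne0$ and $\nu(x_0)=e$.} Take coordinates with $x_0=0$ and $e=(1,0)$, and write $z=x_1+ix_2$. Let $V(x_1)$ solve $V'=-G(V)$, $V(0)=u(0)$. It solves the same equation as $u$, and $u-V$ has a singular zero at the origin. Moreover $u\not\equiv V$, since otherwise $P\equiv0$ by analyticity. By (P4), the leading term of $u-V$ is harmonic of some degree $n\ge2$. Hence
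\[
\big(\partial_1u+G(u)\big)-i\,\partial_2u=az^{n-1}+O(|z|^n),\qquad a\ne0 .
\]
By \eqref{dz0}, $\partial_1\zeta_0-i\partial_2\zeta_0$ is $-\frac12$ times the square of the left-hand side. Also $2P=(\partial_1u+G)(\partial_1u-G)+(\partial_2u)^2$. Therefore
\begin{align*}
P&=-g(0)\operatorname{Re}(az^{n-1})+O(|z|^n),\\
\zeta_0-\zeta_0(0)&=-\frac{\operatorname{Re}(a^2z^{2n-1})}{2(2n-1)}+O(|z|^{2n}).
\end{align*}
A sector in which $\operatorname{Re}(az^{n-1})>0$ has opening $\pi/(n-1)$, and across it the argument of $z^{2n-1}$ varies by more than $2\pi$. So along some ray from the origin we have $P<0$ and $\zeta=\zeta_0>\zeta(0)$ for small $|z|>0$, a contradiction.

\emph{Case 5: $P(x_0)=0$ and $\nabla u(x_0)=0$.} Then $u(x_0)=s_0$ and $\Delta u(x_0)<0$. Choose a unit vector $\xi$ with $\partial_{\xi\xi}u(x_0)<0$, and put $x_\pm=x_0\pm\varepsilon\xi$. For small $\varepsilon$ we have $u(x_\pm)\le s_0-c\varepsilon^2$, so $A(s_0)-A(u(x_\pm))\ge c\varepsilon^3$. Since $U_t(R(t))\le u$ in \eqref{near},
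\[
\zeta(x_\pm)-\zeta(x_0)\ge e\cdot\big(W(x_\pm)-W(x_0)\big)-(P^+e\cdot y)(x_\pm)+c\varepsilon^3,
\]
where the middle term is read as $0$ if $P\le0$.

Both $P$ and $T=DW$ are smooth and vanish to second order at $x_0$. By Proposition \ref{fol}, $y=-(2/f(s_0)+o(1))\nabla u$ as $x\to x_0$ in $\Omega_+$. So each of the first two terms has the form $\pm c'\varepsilon^3+o(\varepsilon^3)$. Adding the two inequalities gives $\zeta(x_+)+\zeta(x_-)>2\zeta(x_0)$ for small $\varepsilon$, a contradiction.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{mink}]
Existence is given by the pair $(K_{t_*},v_{t_*})$ of Proposition \ref{family}. Let $(\Omega,u)$ be any admissible pair with flux $\mu$. If $x\in\partial\Omega$ has normal angle $\theta$, then $t=t(x)>t_0$, and $y(x)$ is the point of $\partial K_t$ with the same normal. So $\eta(x)=\Gamma(\theta)-\Gamma_t(\theta)$. Let $\theta_1=\theta_0$ if $t\le t_*$ and $\theta_1=\theta_0+\pi$ if $t>t_*$, and take $|\theta-\theta_1|\le\pi$. By \eqref{Gamma}, \eqref{norm} and the monotonicity of $\mu_t$,
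\begin{equation}\label{zb}
\zeta(x)=-\int_{\theta_1}^\theta|\mu-\mu_t|(\alpha)\,\sin(\alpha-\theta_1)\,d\alpha\le0 .
\end{equation}
Hence $\zeta\le0$ in $\overline\Omega$ by Proposition \ref{maxp}, for every choice of $e$.

Suppose that $t\not\equiv t_*$ on $\partial\Omega$. Let $\bar x\in\partial\Omega$ maximize $|t-t_*|$ on $\partial\Omega$, and let $\epsilon=\pm1$ be the sign of $t_*-t(\bar x)$. Choose $e=\epsilon\,\nu(\bar x)$. Then $\zeta(\bar x)=0$ by \eqref{zb}. By \eqref{bdry} and \eqref{Gamma}, at $\bar x$,
\[
E_{\tau\tau}=gP\Big(\frac1{\mu_t}-\frac1\mu\Big),
\]
which has the sign $\epsilon$. Also $\nabla t(\bar x)$ is normal to $\partial\Omega$. So \eqref{dmatch} and Lemma \ref{alg} give $\epsilon\,\partial_\nu t(\bar x)>0$.

Since $\kappa>0$, the set $\{\nu=\nu(\bar x)\}$ is near $\bar x$ a curve entering $\Omega$ transversally. Along this curve $\epsilon t$ decreases strictly as we leave $\bar x$. The first row of \eqref{dmatch} says that $\nu\cdot(dy-dx)=\chi\,dt$. So on this curve \eqref{deta} gives
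\[
d\zeta=\epsilon\,\nu\cdot d\eta=-\frac mg\,d(\epsilon t).
\]
By Lemma \ref{mpos}, $\zeta$ increases strictly and becomes positive. This is a contradiction.

Thus $t\equiv t_*$ on $\partial\Omega$. Then $u$ and $v_{t_*}$ have the same boundary value $P(\theta)$ and the same flux, hence the same $\rho(\theta)$. After a translation, $\Omega=K_{t_*}$ and the two solutions have the same Cauchy data. By (P4), $u=v_{t_*}$.
\end{proof}

\begin{remark}\label{all}
The proof also shows that every admissible pair has index one.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be any solution. Write $\Omega=\{r\,a(\varphi)<1\}$ in polar coordinates about an interior point. The curvature of $\partial\Omega$ is a positive multiple of $a''+a\ge0$. Fix an open arc $\Sigma\subset\partial\Omega$ on whose closure it is positive.

\emph{Step 1: approximation by admissible pairs.} We follow \cite{BCDT,CLPZZ}. Let $\phi_1,\dots,\phi_d$ be a basis of the Dirichlet kernel of $L=\Delta+f'(u)$, where possibly $d=0$. By (P4), the functions $\partial_\nu\phi_i$ are linearly independent on $\Sigma$. So we can choose smooth functions $a_j(\varphi)$ supported in $\Sigma$ such that the matrix $\big(\int_\Sigma gV_j\,\partial_\nu\phi_i\,ds\big)$ is invertible. Here $V_j$ is the normal velocity of the boundary under the variation $a_j$ of $a$.

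Consider the domains defined by $a+\varepsilon+\sum c_ja_j$, and pull the equation back to $\Omega$. At $\varepsilon=0$, $c=0$, the derivative of the equation in $c_j$, tested with $\phi_i$, is the entry of the matrix above. So the derivative with respect to $c$ and the unknown function is surjective. The implicit function theorem gives $c(\varepsilon)\to0$ and solutions $u_\varepsilon$ whose pull-backs converge to $u$ in $C^{2,\delta}(\overline\Omega)$. For small $\varepsilon>0$ these solutions are positive and their domains have positive curvature. By Remark \ref{all}, these pairs have index one.

\emph{Step 2: Morse index and non-degeneracy.} Let $\mathcal H_\Sigma\supset H^1_0(\Omega)$ consist of the $H^1$ functions whose trace is $C^1$ with support in $\Sigma$. The form $Q$ of $u$ is well defined on $\mathcal H_\Sigma$, and it is the limit there of the pulled-back forms of $u_\varepsilon$. So it has no two-dimensional negative subspace in $\mathcal H_\Sigma$. Since $Q(u,u)<0$, the Morse index of $u$ is one.

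Let $\phi\in H^1_0(\Omega)$ and $L\phi=0$. Then $Q(\phi,u)=Q(\phi,\phi)=0$. As in \eqref{null}, it follows that $0=Q(\phi,\psi)=\int_\Sigma\psi\,\partial_\nu\phi\,ds$ for all $\psi\in\mathcal H_\Sigma$. So $\partial_\nu\phi=0$ on $\Sigma$, and $\phi\equiv0$.

\emph{Step 3: uniqueness.} The functions $(1-s)a+s$, $0\le s\le1$, define a smooth family of smooth convex domains $\Omega_s$ joining $\Omega$ to a disc. The solutions in $\Omega_s$ are uniformly bounded by the blow-up argument of Gidas and Spruck \cite{GS}, and their maxima are at least $1$. So, after pulling back to a fixed domain, they form a compact set in $C^{2,\delta}$. By Step 2 they are all non-degenerate. Hence their number is finite and locally constant in $s$. By Theorem \ref{thmA} it equals one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A least energy solution exists, and isometries of $\Omega$ map solutions to solutions. So the first two assertions follow from uniqueness. The dependence on $\lambda$ follows from non-degeneracy. Finally, Gallo, Mosconi and Squassina \cite{GMS} proved that in a bounded convex planar domain, for all $\lambda>0$ and $p>1$, the equation $-\Delta w=\lambda(w^p-w)$ has a positive Dirichlet solution with $w^{-(p-1)/2}$ convex. By uniqueness, $u=\lambda^{1/(p-1)}w$.
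\end{proof}

\end{document}
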